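\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\bar}{\overline}
\newcommand{\pa}{\partial}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\loc}{\mathrm{loc}}

\title[]{A Note on the Algebraicity of Complete Integrable Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}

\begin{document}
\maketitle

Away from the singular fibres, the base of an algebraically completely
integrable system is a special K\"ahler manifold in the sense of
Freed~\cite{Fr}, and Lu~\cite{Lu} showed that such a manifold is flat if
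it is complete. So the Coulomb branches of Seiberg-Witten theory and the
bases of Hitchin systems can be complete only after the discriminant is
put back, and one would like to know what completeness implies then. We
prove that it forces the system to be algebraic: \textsl{a complete simply
connected base is a quasi-projective variety, on which the discriminant
and the family of abelian varieties are algebraic} (Theorem~\ref{main}).
As a consequence, \textsl{a complete simply connected hyperk\"ahler
manifold with a projective Lagrangian fibration over a complex manifold is
quasi-projective} (Theorem~\ref{hk}). This proves Yau's compactification
conjecture~\cite{Y} for these manifolds in every dimension, with no
hypothesis on curvature, volume growth or topological type. Without the
fibration the statement is false~\cite{AKL}.

The singularities of special K\"ahler metrics were studied
in~\cite{Ha,TZ}, compact bases in~\cite{Hw,LT}, and complete hyperk\"ahler
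four-manifolds with square integrable curvature in~\cite{SZ}. For smooth
K\"ahler metrics of nonnegative bisectional curvature, algebraicity under
growth conditions goes back to Mok~\cite{Mo} and G.~Liu~\cite{Liu}, and a
proof of Yau's uniformization conjecture for positive curvature is given
in~\cite{OA}. Our metrics are singular and in general not strictly
positively curved, and we must control the period map as well as the
manifold. We borrow from Ni and Tam~\cite{NT} the idea of making a
plurisubharmonic function strictly plurisubharmonic by diffusion, and from
Mok the use of multiplicity estimates. Weights of slow growth are also
central in~\cite{DPS}.

\begin{definition}
Let $B$ be a connected complex manifold of dimension $n$, let $D$ be a
closed analytic hypersurface, which may be empty or have infinitely many
components, and let $M=B\setminus D$. A singular special K\"ahler
structure on $B$ consists of a K\"ahler form $\omega$ on $M$, a flat
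torsionfree symplectic connection $\nabla^\flat$ on $M$ with
$d_{\nabla^\flat}I=0$, and a $\nabla^\flat$-parallel lattice $V\subset TM$
on which $\omega$ is integral, such that

(a) $\omega$ extends to a closed current on $B$ which has locally bounded
potentials and dominates a smooth Hermitian form;

(b) $V$ has nontrivial monodromy around each component of $D$.

\noindent It is complete if every path of finite length in $M$ has a limit
in $B$.
\end{definition}

By~\cite{Fr}, $V$ is a polarized variation of Hodge structure of weight
one. The projection to the $(1,0)$ part is a holomorphic isomorphism
$\sigma$ from $TM$ to the Hodge bundle $E$. It is closed as a 1-form with
values in $V\otimes\C$, and it carries $\omega$ to the Hodge metric. The
associated family of abelian varieties is $T^*M/V^*$. By the curvature
formula in~\cite{Lu}, the bisectional curvature of $\xi,\xi'$ is a positive
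multiple of $|F(\xi,\xi',\cdot)|^2$, where $F$ is the cubic form. So it is
nonnegative, and $M$ is flat if it is Ricci flat.

Condition (b) is only a normalization. If the data are given off any
proper analytic subset and satisfy (a), then $V$ and the period map extend
to the complement of the hypersurfaces with nontrivial monodromy. So do
$\sigma$ and $\sigma^{-1}$, the first being locally square integrable and
the second locally bounded.

We recall the following from~\cite{Sc}. On a cover which trivializes
$V/3V$, the monodromies around a normal crossing divisor
$w_1\cdots w_r=0$ are unipotent. The bundle $E$ then has a canonical
extension $\bar E$, compatible with pull-back, and in a frame of $\bar E$
the Hodge metric $h$ satisfies
\begin{equation}\label{hodge}
c\leq h\leq C\Big(1+\sum\big|\log|w_i|\big|\Big).
\end{equation}

The next fact is local. For compact hyperk\"ahler manifolds compare
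\cite{TZ}; the last step of the proof is taken from~\cite{Li}.

\begin{theorem}\label{dist}
The length metric $d$ of $M$ extends to a distance on $B$ which induces
the topology of $B$.
\end{theorem}

{\bf Proof:} Let $\omega=dd^c\ph$ on a small ball $U$. Extend the cover of
$U\setminus D$ trivializing $V/3V$ to a finite cover of $U$ and resolve it.
We get a proper surjection $q:W\to U$ such that $q^{-1}(D)$ has normal
crossings. The current $dd^c(\ph\circ q)$ has locally finite mass. By the
lower bound in~\eqref{hodge}, $q^*\sigma$ is a square integrable, hence
holomorphic, section of $\Omega^1_W\otimes\bar E$. By the upper bound,
$\ph\circ q$ has Laplacian in every $L^p_\loc$, so it is locally Lipschitz.
The {\L}ojasiewicz inequality for $|q(w)-q(w')|$ on $W\times W$ shows that
$\ph$ is H\"older continuous, say with exponent $\alpha$. Hence $\omega$
has mass $O(r^{2n-2+\alpha})$ in Euclidean balls of radius $r$.

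For $x\in M$, the squared Euclidean gradient of $\min(d(x,\cdot),1)$ is at
most a multiple of the Euclidean trace of $\omega$. Morrey's lemma gives
$d(x,x')\leq C|x-x'|^{\alpha/2}$ locally. A lower bound $c|x-x'|$ follows
from (a). \qed

From now on the structure is complete, so $(B,d)$ is a proper geodesic
space. Let $m$ be the volume measure and $\nabla$ the Levi-Civita
connection of $M$. We normalize $dd^c$ so that $\Delta=\tr_\omega dd^c$ is
the Riemannian Laplacian, and write psh for plurisubharmonic. The word
\textsl{local} refers to $B$. Thus $H^1_\loc$ consists of the tensors $f$
on $M$ for which $f$ and $\nabla f$ are square integrable near every point
of $B$.

By (a), smooth functions on $B$ have locally bounded gradient and
Laplacian. By the Chern-Levine-Nirenberg inequalities, $m$ is locally
finite, locally bounded psh functions lie in $H^1_\loc$, and for a local
equation $s$ of $D$ the cutoff
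\[
\chi_k=\min\big(1,\max(0,2+k^{-1}\log|s|)\big)
\]
has energy $O(1/k)$. We patch these by a partition of unity. Truncating
and then cutting off, we see that an $H^1$ tensor with compact support in
$B$ is a limit of tensors with compact support in $M$. In particular, if
$f\in H^1_\loc$ and $g\in L^2_\loc$, a weak inequality $\Delta f\geq g$ on
$M$ holds on $B$.

On $M$ we have the Weitzenb\"ock formula
\begin{equation}\label{weitz}
-dd^c\Delta f=(\nabla^*\nabla+\cR)\,dd^cf,\qquad
(\cR\rho)_{i\bar i}=\sum_j b_{ij}(\rho_i-\rho_j),
\end{equation}
where the frame diagonalizes $\rho$, the $\rho_i$ are its eigenvalues, and
$b_{ij}=b_{ji}\geq0$ are multiples of bisectional curvatures. Together
with Bochner's formula this gives, for Lipschitz $\chi$ with compact
support in $M$,
\begin{align}
\int\chi^2|\nabla^2f|^2&\leq
C\int\big(\chi^2(\Delta f)^2+|\nabla\chi|^2|\nabla f|^2\big),\label{b1}\\
\int\chi^2|\nabla dd^cf|^2&\leq
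C\int\big(\chi^2|\nabla\Delta f|^2+|\nabla\chi|^2|dd^cf|^2\big).\label{b2}
\end{align}
The support of $\chi$ may meet $D$ if $\nabla f$, respectively $dd^cf$, is
locally bounded. In~\eqref{b1} it may also do so if $\nabla f\in H^1_\loc$,
by the integrated Bochner inequality for the form $\chi\,df$.

\begin{prop}\label{reg}
Let $v\in H^1_\loc$. If $\Delta v\in L^2_\loc$, then
$\nabla v\in H^1_\loc$. If $\Delta v\in H^1_\loc$, then
$dd^cv\in H^1_\loc$.
\end{prop}

{\bf Proof:} We begin with a pointwise remark. Let $P$ be a smooth
Hermitian metric on the cotangent bundle of an open set of $\C^n$, and
suppose that the function $P^{i\bar j}(z)\xi_i\bar\xi_j$ has nonnegative
Levi form at the points over $0$. Let $\rho\geq0$ be a smooth closed
$(1,1)$-form with a null vector $e$ at $0$. Then
\begin{equation}\label{null}
\pa_e\pa_{\bar e}\tr_P\rho\geq0\quad\text{at }0.
\end{equation}
Indeed, we may assume that $P(0)$ is the identity and $e=\pa_1$. Put
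$Z_a=\pa_a+z^1\pa_1P^{i\bar a}(0)\,\pa_i$. On the $z^1$-axis,
$P-\sum Z_a\otimes\bar Z_a$ is $O(|z^1|^2)$, and the hypothesis says that
its $\pa_1\pa_{\bar1}$ derivative at $0$ is semipositive. So it is enough
to consider $\rho(Z,\bar Z)$ for a holomorphic vector field $Z$, with flow
$\psi_s$. Since $\rho$ has a potential,
\[
\pa_e\pa_{\bar e}\,\rho(Z,\bar Z)
=\pa_s\pa_{\bar s}\big|_{s=0}(\psi_s^*\rho)(e,\bar e).
\]
This is nonnegative, because the function of $s$ has a minimum at $0$.

Now work in a small coordinate ball $U$ around a point $x\in B$. The dual
metric $H(z,\xi)=|\xi|^2$ is psh on $T^*M$ by the sign of the curvature. It
is locally bounded by (a), so it is psh across $D$. Convolution in $z$
gives smooth, uniformly bounded, psh Hermitian forms $H_\ep\geq H$. Choose
$\eta\in C_c^\infty(U)$ with $0\leq\eta\leq1$ and $\eta=1$ on a ball
$U'\ni x$. Place $U$ in a flat torus with K\"ahler form $\omega_0$ and dual
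metric $H_0$, and set $P=\eta H_\ep+\ep H_0$. For a smooth closed form
$\theta$ with $\frac12\omega_0\leq\theta\leq2\omega_0$, solve on the torus
the linear equation
\[
w=\tau\tr_P\rho,\qquad \rho=\theta+dd^cw.
\]
We claim that there are $\tau_0$ and $C$, independent of $\ep$ and
$\theta$, such that
\begin{equation}\label{claim}
0\leq w\leq C\tau(\eta+\ep),\qquad\rho>0,\qquad\tr_{H_\ep}\rho\leq C
\qquad(0<\tau\leq\tau_0).
\end{equation}

Since $P\leq C(\eta+\ep)H_0$, a fixed multiple of $\tau(\eta+\ep)$ is a
supersolution for small $\tau$, which gives the first inequality. Since
$P\geq c(\eta+\ep)H_\ep$, the third follows whenever $\rho\geq0$. For fixed
$\ep$ we have $\rho\to\theta$ smoothly as $\tau\to0$. Consider the first
$\tau$ for which $\rho$ has a unit null vector $e$ at some point $z_0$. Put
$f=\eta\tr_{H_\ep}\rho$. If $\eta(z_0)=0$, then $f$ has a minimum at $z_0$.
Otherwise, the inequality $|d\eta|^2\leq C\eta$ gives
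$dd^c\log\eta\geq-C\omega_0/\eta$. So~\eqref{null} applies to
$e^{A|z-z_0|^2}\eta H_\ep$ with $A=C/\eta(z_0)$, and
$\pa_e\pa_{\bar e}f\geq-Af(z_0)\geq-C$. It also applies to $H_0$. In both
cases
\[
0=\rho(e,\bar e)=\theta(e,\bar e)+\tau\,dd^c(\tr_P\rho)(e,\bar e)
\geq\tfrac12-C\tau .
\]
This proves~\eqref{claim}.

Fix $\tau=\tau_0$. For $u\in C_c^\infty(U')$ let $v_\ep$ solve
$v_\ep-\tau\tr_Pdd^cv_\ep=u$. Apply~\eqref{claim} to $\omega_0$ and to
$\omega_0+\delta\,dd^cu$ with $\delta$ small, and subtract. We obtain
\[
|v_\ep-u|\leq C_u(\eta+\ep),\qquad|dd^cv_\ep|_\omega\leq C_u .
\]
The $v_\ep$ are smooth across $D$, so they are bounded in $H^1_\loc(U)$ and
\eqref{b1} applies to them. A subsequence converges, smoothly on
$M\cap\{\eta>0\}$, to a function $Ru$ with
\[
Ru-\tau\eta\Delta Ru=u,\qquad|Ru-u|\leq C_u\eta,\qquad|dd^cRu|\leq C_u .
\]
In particular \eqref{b2} applies to $Ru$. Hence on a smaller ball the
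$H^1$ norm of $\nabla Ru$ is bounded by the $L^2$ norms of $Ru$ and
$\Delta Ru$ on a larger one, and the $H^1$ norm of $dd^cRu$ is bounded by
their $H^1$ norms. The constants do not depend on $u$.

Given $v$, multiply it by a smooth cutoff so that it is supported in $U'$,
and put $u=v-\tau\Delta v$. Choose $u_k\in C_c^\infty(U'\cap M)$ tending to
$u$ in $L^2$, and also in $H^1$ near $x$ under the second hypothesis. The
function $f=Ru_k-v$ vanishes where $\eta=0$ and satisfies
$f-\tau\eta\Delta f=u_k-u$. Multiplying by $f/\eta$ gives
\[
\tau\|\nabla f\|^2+\|f\|^2\leq\|f\|\,\|u_k-u\| .
\]
So $Ru_k\to v$ in $H^1$, and $\Delta Ru_k\to\Delta v$ near $x$ in $L^2$,
respectively in $H^1$. The estimates pass to $v$. \qed

Fix a small closed coordinate ball $K\subset M$ with centre $p$. Let $\cE$
be the space of functions $f$ with $\int f^2e^{-\ep d(p,\cdot)}<\infty$ for
every $\ep>0$, and let $\cP$ be the cone of psh functions on $B$ which lie
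in $\cE$ and are bounded below. For $\lambda>0$ put
\[
G_\lambda=\lambda(\lambda-\Delta)^{-1},\qquad G=G_1 .
\]
The energy inequality with weights $e^{\pm\ep d(p,\cdot)}$, $\ep$ small,
shows that $G_\lambda$ maps weighted $L^2$ to weighted $H^1$. So
$G_\lambda$ acts on $\cE$. The same inequality gives the maximum principle
\begin{equation}\label{mp}
f\in\cE\cap H^1_\loc,\quad(\lambda-\Delta)f\geq0
\quad\Longrightarrow\quad f\geq0 .
\end{equation}
In particular $G_\lambda u\geq u$ for $u\in\cP$.

The first assertion below follows the pattern of~\cite{Ho}; for related
results on singular K\"ahler metrics see~\cite{GSS}.

\begin{theorem}\label{psh}
The space $(B,d,m)$ satisfies the condition $RCD(0,2n)$, and $G$ maps
$\cP$ to itself.
\end{theorem}

{\bf Proof:} By the density noted above, the Cheeger energy is
$\int|\nabla f|^2$. A function with $|\nabla f|\leq1$ is 1-Lipschitz by the
definition of $d$. By~\cite{EKS} it remains to prove the weak Bochner
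inequality and a bound $m(B(p,r))\leq Ce^{Cr^2}$.

Let $f,\Delta f\in H^1$. Proposition~\ref{reg} and~\eqref{b1} give
$\nabla f\in H^1$. With $Q=|\nabla f|^2$, we have on $M$
\[
\frac12\Delta\frac{kQ}{k+Q}\geq\frac{k^2}{(k+Q)^2}
\Big(\frac{(\Delta f)^2}{2n}+\langle\nabla f,\nabla\Delta f\rangle\Big)
-\frac{4k^2Q}{(k+Q)^3}|\nabla^2f|^2 .
\]
The function $kQ/(k+Q)$ is in $H^1$ and the right side is integrable, so
this may be tested against any bounded nonnegative $H^1$ function. Letting
$k\to\infty$ gives the weak Bochner inequality. Similarly, for
$0\leq f\in C_c^\infty(M)$, the function $|\nabla e^{t\Delta}f|$ is an $H^1$
subsolution of the heat equation, so
$|\nabla e^{t\Delta}f|\leq e^{t\Delta}|\nabla f|$. Wang's
argument~\cite{Wa}, applied along paths in $M$, gives
$(e^\Delta f(p))^2\leq e^{d(p,x)^2/2}\,e^\Delta(f^2)(x)$. Integrating in $x$
gives the volume bound.

We may therefore use the Bishop-Gromov and Poincar\'e inequalities, the
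resulting mean value and weak Harnack inequalities, and the two-sided
Gaussian bounds for the heat kernel~\cite{JLZ}.

Let $u\in\cP$, $v=Gu$ and $\rho=dd^cv$. As $\Delta v=v-u\in H^1_\loc$,
Proposition~\ref{reg} gives $\rho\in H^1_\loc$, and~\eqref{b1} gives
$|\rho|\in\cE$. By~\eqref{weitz},
\begin{equation}\label{system}
(1+\nabla^*\nabla+\cR)\rho=dd^cu\geq0\quad\text{on }M.
\end{equation}
The form $\cR\rho$ is nonpositive on an eigenvector of the least eigenvalue
$\ell$ of $\rho$. Hence $(1-\Delta)\ell\geq0$ on $M$. This holds in the
barrier sense when $u$ is smooth, and weakly in general by local
regularization of $u$. Since $\ell\in\cE\cap H^1_\loc$, \eqref{mp} gives
$\ell\geq0$. So $v$ is psh on $M$. It is locally bounded above by the mean
value inequality, and $v\geq u$. Thus $v\in\cP$. \qed

We shall use the $L^2$ estimate of~\cite{De} in the following form.

\begin{prop}\label{horm}
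Let $S\subset B$ be finite and let $v$ be a locally bounded psh function
on $B$. Suppose that on a fixed neighbourhood of $S$ we have
$dd^cv\geq c\omega$ and $|v-2\operatorname{Re}g|\leq C$, with $g$
holomorphic. For $k\geq k_0$ there is a holomorphic function $a$ on $B$
such that $ae^{-kg}$ has prescribed 1-jets at $S$ and
\[
\int|a|^2e^{-kv}\leq C'.
\]
Here $k_0$ and $C'$ depend on $v$ and $g$ only through $c$ and $C$.
\end{prop}

{\bf Proof:} The manifold $M$ has a complete K\"ahler metric: add to
$\omega$ small multiples of $dd^c(\chi^2/\log(-\log|s|))$, for local
equations $s$ of $D$ and a locally finite family of cutoffs $\chi$. Since
$\omega$ has nonnegative Ricci curvature, \cite{De} applies with the weight
$kv+\psi$, where $\psi\leq0$ is supported near $S$ and equals
$(n+1)\log|z-x|^2$ near $x\in S$. Cut off $e^{kg}$ times polynomials with
the given jets, and correct by solving $\bar\pa$. As $m$ dominates a smooth
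volume form, the result extends across $D$ and has the same jets. \qed

We call $B$ \textsl{irreducible} if $TM$ has no nontrivial complex
subbundle parallel for $\nabla$. Let $\nu_u$ denote the measure $\Delta u$.

\begin{prop}\label{strict}
Let $B$ be irreducible and noncompact. For each compact $K'\subset B$
there is $c>0$ such that all $u\in\cP$ satisfy
\begin{equation}\label{spread}
\nu_{Gu}(K)\geq c\,\nu_u(K'),\qquad
dd^cGu\geq c\,\nu_u(K)\,\omega\ \text{ on }K'.
\end{equation}
Moreover $\nu_u(K)>0$ for some $u\in\cP$, and every psh function on $B$
which is bounded above is constant.
\end{prop}

{\bf Proof:} The function $f=\Delta Gu=Gu-u$ is nonnegative and
$(1-\Delta)f=\nu_u$. So $\nu_u(K')$ is at most a multiple of the integral
of $f$ over a neighbourhood of $K'$. The weak Harnack inequality gives the
first estimate.

Choose a connected smooth domain $U\Subset M$ which contains $K$ and has
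irreducible holonomy; this is possible because Grassmannians are compact.
Let $\Gamma(x,y)$ be the Dirichlet Green kernel on $U$ of the operator
in~\eqref{system}. By the maximum principle for the least eigenvalue,
$\Gamma$ preserves semipositivity, and
$dd^cGu\geq\int_K\Gamma(\cdot,y)\,dd^cu(y)$. Let $\beta\neq0$ be a
semipositive form at $y$. The trace of $\Gamma(\cdot,y)\beta$ is a scalar
Green function, hence positive. Its kernel is a parallel subbundle over
$U\setminus\{y\}$ by Hamilton's strong maximum principle (see~\cite{NT}),
hence zero. By compactness $\Gamma(x,y)\beta\geq c(\tr\beta)\omega$ for
$y\in K$ and $x$ in a fixed closed ball in $U\setminus K$. So the least
eigenvalue $\ell$ of $dd^cGu$ is at least $c\,\nu_u(K)$ on that ball. As
$\ell$ is a nonnegative supersolution on $B$, the weak Harnack inequality
gives the second estimate.

Let $o\in M$. Almost every $x$ is joined to $o$ by a unique geodesic
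$\gamma_x:[0,1]\to B$ with $\gamma_x(0)=o$, and $x\mapsto\gamma_x(t)$ pushes
$m$ forward to at most $t^{-2n}m$ \cite{GRS}. Since the energies of the
$\chi_k$ tend to zero, almost no $\gamma_x$ meets $D$. The second variation
formula then gives $dd^cd(o,\cdot)\leq C\omega/d(o,\cdot)$ almost
everywhere. By local semiconcavity this holds in the sense of currents on
$M\setminus\{o\}$. As $o\to\infty$, a subsequence of $d(o,p)-d(o,\cdot)$
therefore tends to a nonconstant Lipschitz psh function $b$. Then
$u=\log(1+e^b)$ lies in $\cP$ and $\nu_u\neq0$, so $\nu_{Gu}(K)>0$.

Finally let $u$ be nonconstant, psh and bounded above. Then $G^2e^{2u}$ is
bounded and, by~\eqref{spread}, strictly psh. Proposition~\ref{horm} gives
a nonconstant holomorphic function $a\in L^2$. By completeness this
contradicts $\int\chi^2|\nabla a|^2\leq4\int|\nabla\chi|^2|a|^2$. \qed

Polynomial growth is the wrong notion on $B$: the base of a rational
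elliptic surface with a smooth fibre removed has a cylindrical end. We use
instead the least possible growth of a psh function. The point
of~\eqref{spread} is that strictly psh functions attain it.

\begin{prop}\label{field}
Let $B$ be irreducible and noncompact. There is a field $\cK$ of
meromorphic functions on $B$, finitely generated and of transcendence
degree $n$ over $\C$, with the following properties.

(i) At any finite subset of $B$, all 1-jets are attained by elements of
$\cK$ which are holomorphic there.

(ii) If $t$ is a bounded holomorphic section of $TM^{\otimes r}$ and
$h_1,\dots,h_r\in\cK$, then $t(dh_1,\dots,dh_r)\in\cK$.
\end{prop}

{\bf Proof:} Let $\mu$ be a probability measure with smooth density
supported in $K$. For $\lambda\leq\frac12$ put $\mu_\lambda=G_\lambda\mu$.
These are probability measures with uniformly bounded densities. Define
\begin{gather*}
\|u\|_\lambda=\int u^+d\mu_\lambda+\int u^-d\mu,\\
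T(\lambda)=\inf\{\|u\|_\lambda:u\in\cP,\ \nu_u(K)=1\}.
\end{gather*}
By Proposition~\ref{strict}, $T(\lambda)$ is finite. From $Gu\geq u$ and
$(1-\lambda)G_\lambda G=G_\lambda-\lambda G$ we get
$\|Gu\|_\lambda\leq2\|u\|_\lambda$. With~\eqref{spread} this gives
\begin{equation}\label{mass}
T(\lambda)\,\nu_u(K')\leq C(K')\,\|u\|_\lambda .
\end{equation}
By truncation from below, \eqref{mass} holds for $K'=K$ and every psh
$u\not\equiv-\infty$ with $u^+\in\cE$.

We have $T(\lambda)\to\infty$ as $\lambda\to0$. Indeed, the Gaussian lower
bound and the mean value inequality give $u\leq C\|u\|_\lambda$ on
$B(p,\lambda^{-1/2})$. If $T$ stayed bounded along a sequence, almost
minimizers would subconverge to a psh function $u$ which is bounded above
and has $\nu_u(K)\geq1$. This contradicts Proposition~\ref{strict}.

Choose $\lambda_j\to0$, and write $\mu_j$, $T_j$, $\|\cdot\|_j$. Limits in
$j$ are taken along a fixed nonprincipal ultrafilter. Take $u_j\in\cP$ with
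$\nu_{u_j}(K)=1$ and $\|u_j\|_j\leq2T_j$, and put $v_j=G^Nu_j$ for a large
$N$ depending only on $n$. Then on each compact set, with constants
independent of $j$,
\begin{equation}\label{weights}
c\,\omega\leq dd^cv_j\leq C\omega,\qquad\|v_j\|_j\leq CT_j .
\end{equation}
The lower bound is~\eqref{spread}. For the upper bound, the functions
$f_i=\Delta G^iu_j\geq0$ are uniformly bounded in $L^1_\loc$
by~\eqref{mass} and satisfy $(1-\Delta)f_{i+1}=f_i$. Each step gains a
fixed amount of integrability, so $f_N$ is uniformly locally bounded.

Cover $B$ by coordinate balls $U_\alpha$, one of which contains $K$.
By~\eqref{weights} and (a), the currents $dd^cv_j$ have uniformly bounded
potentials on $U_\alpha$. So there are holomorphic functions $g_{j\alpha}$
with $|v_j-2\operatorname{Re}g_{j\alpha}|\leq C_\alpha$. The limits of
$\exp(g_{j\beta}-g_{j\alpha})$ define a line bundle $L$. Call a holomorphic
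tensor $a$ with values in $L^k$, $k\geq0$, \textsl{admissible} if it is the
locally uniform limit of $a_je^{-kg_{j\alpha}}$, where the $a_j$ are
holomorphic tensors on $B$ with
\[
\log^+|a_j|\in\cE,\qquad
A=\lim\frac1{T_j}\int\log^+|a_j|\,d\mu_j<\infty .
\]
Sums, products and contractions of admissible tensors are admissible. Let
$\cK$ be the field of quotients of admissible sections of the same power
of $L$.

Proposition~\ref{horm} gives functions $a_j$ with prescribed jets and
$\int|a_j|^2e^{-kv_j}\leq C$. Their limit is admissible because
\[
\log^+|a_j|^2\leq kv_j^++\log(1+|a_j|^2e^{-kv_j}).
\]
This proves (i).

A tensor $t$ as in (ii) extends to $B$ by (a), and is admissible with
$k=0$. So (ii) follows if $a\,db-b\,da$ is admissible for admissible
sections $a,b$ of $L^k$. Put $u=\log(1+|a_j|^2)\in\cP$. Then
\[
\log^+|da_j|^2\leq2u+\log(1+C\Delta u),\qquad
\int\Delta u\,d\mu_j=\lambda_j\int u\,(d\mu_j-d\mu)=O(T_j).
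\]
Also $\Delta u$ is integrable against every $e^{-\ep d(p,\cdot)}$, by
Caccioppoli's inequality for $u$, so $\log^+|da_j|\in\cE$. The same holds
for $b_j$, and (ii) follows.

Now let $a\neq0$ be an admissible section of $L^k$. By~\eqref{weights},
\[
\|\log|a_j|\,\|_j\leq(A+Ck+o(1))\,T_j .
\]
By~\eqref{mass}, the zero divisors of the $a_j$ have mass at most
$C(A+k)+o(1)$ in $K$. Passing to the limit and using Lelong's inequality,
we get
\begin{equation}\label{mult}
\operatorname{ord}_pa\leq C(A+k).
\end{equation}
We conclude with Siegel's argument. Let $y_i=a_i/a_0\in\cK$ be coordinates
at $p$, and let $h=b_1/b_0\in\cK$ satisfy no equation of degree at most $s$
over $\C(y)$. The sections $a_0^rb_0^sP(y,h)$ with $\deg_yP\leq r$ and
$\deg_hP\leq s$ form a space of dimension $(s+1)\binom{r+n}n$.
By~\eqref{mult}, its nonzero elements have order at most $C_1r+C_2s$ at
$p$, with $C_1$ independent of $h$. The coefficients of $P$ do not affect
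$A$, since $T_j\to\infty$. Counting jets and letting $r\to\infty$, we get
$s+1\leq C_1^n$. Hence $\cK$ is a finite extension of $\C(y)$. \qed

We call a special K\"ahler structure with lattice on a smooth
quasi-projective variety $Z$ \textsl{algebraic} if the family of abelian
varieties and the isomorphism $\sigma$ are algebraic. An \textsl{arc} is a
germ of a holomorphic map from a punctured disc to $Z$ which extends over
the origin in a compactification of $Z$. Its \textsl{centre} is the image
of the origin.

\begin{prop}\label{arcs}
Let $Z$ carry an algebraic special K\"ahler structure with $V/3V$ trivial.
There is a smooth projective compactification $\bar Z$ with simple normal
crossing boundary, dominating any given compactification, such that no arc
of finite area has its centre on the polar divisor of $\sigma$. Here
$\sigma$ is regarded as a rational section of
$\Omega^1_{\bar Z}\otimes\bar E$.
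\end{prop}

{\bf Proof:} By~\eqref{hodge}, an arc has finite area exactly when the
pull-back of $\sigma$ has no pole. Start with any simple normal crossing
compactification. In a local frame of the canonical extension of
$V\otimes\mathcal O$ we have $\nabla^\flat=d+\sum N_i\,dw_i/w_i$, with
commuting nilpotent constant matrices $N_i$. Since $\sigma$ is closed, its
Laurent expansion gives
\[
\sigma=\nabla^\flat a+\sum c_i\frac{dw_i}{w_i},
\]
with $a$ meromorphic and the $c_i$ constant. If $\nabla^\flat a$ is
logarithmic, then $a$ is holomorphic. So the fractional ideal generated by
$1$ and the components of $a$ is globally defined and commutes with
pull-back. Blow up in the boundary to make it principal. Then, at a point
where $a$ is not holomorphic, $a$ has a pole along every arc, and no arc of
finite area is centred there.

Suppose that $a$ is holomorphic at $w$. On an arc with centre $w$ and
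orders of contact $m_i$, the form $\sigma$ is logarithmic with residue
\[
\sum m_i\big(c_i+N_ia(w)\big)\in\bar E_w .
\]
The vectors $(m_i)\geq0$ in $\mathbb Q^r$ for which this vanishes span a
rational polyhedral cone. The image of $\sum m_iN_i$ lies in the weight
zero part of the limit mixed Hodge structure, so it meets $\bar E_w$
trivially. Hence the residue vanishes if and only if $\sum m_ic_i$ lies in
that image. This condition depends only on $(m_i)$ and the chart, so only
finitely many cones occur.

Take a projective toroidal modification, given by a regular subdivision in
which each of these cones is a union of cones. The centre of an arc of
finite area now lies only on boundary divisors along which $\sigma$ is
logarithmic with zero residue. So $\sigma$ is holomorphic there. \qed

\begin{theorem}\label{main}
Let $B$ be a simply connected complex manifold with a complete singular
special K\"ahler structure. Then $B$ is a quasi-projective variety, $D$ is
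an algebraic hypersurface, and the special K\"ahler structure on
$B\setminus D$ is algebraic.
\end{theorem}

{\bf Proof:} We first reduce to the irreducible case. Let
$TM=T_1\oplus T_2$ be a parallel orthogonal splitting into complex
subbundles. The mixed bisectional curvatures vanish, so the cubic form
splits and $M$ is locally a product of special K\"ahler manifolds. The two
components of a local holomorphic 1-form on $B$ are bounded for $\omega$.
As $\omega$ has locally finite mass, they are square integrable for a
smooth metric, and so they extend across $D$. Thus $T_1,T_2$ extend to
complementary holomorphic foliations of $B$.

In a product chart $U_1\times U_2$ the slices of $M$ are connected or
empty. So the structure is a product on
$(U_1\setminus D_1)\times(U_2\setminus D_2)$, where $D_i$ parametrizes the
slices contained in $D$, and by (b) this set is $M\cap(U_1\times U_2)$. The
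proof of de Rham's theorem (see~\cite{BH}) now applies to $(B,d)$. Two
rectifiable paths issuing from a point in the two leaves span a rectangle,
because parallel sides have equal lengths and $d$ is complete. The
rectangles define a local isometry from the product of the universal
covers of the leaves to $B$. It is a covering, hence an isomorphism.

Thus $B=\prod B_i$ with $B_i$ irreducible, and
$V\otimes\mathbb R=\bigoplus V_i$. Write $M_i=B_i\setminus D_i$ for the
regular part of $B_i$. The factors with $D_i=\emptyset$ are flat
by~\cite{Lu}, and together they form a $\C^k$ with constant periods.

We show that $V_i$ is rational when $D_i\neq\emptyset$. Let $e\neq0$ be a
flat section of $V_i$. For a suitable local period matrix $\tau$,
\[
|e|^{-2}=\min\{x^t(\operatorname{Im}\tau)x: x\text{ real},\ x_1=1\},
\]
so $-|e|^{-2}$ is a negative psh function, and it extends to $B_i$. It is
constant, by compactness or by Proposition~\ref{strict}, whose proof used
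the lattice only through Theorem~\ref{dist}. A flat section of constant
Hodge norm has flat Hodge components. By irreducibility these span
$V_i\otimes\C$, which contradicts (b). So $V_i$ has no invariants. Being
symplectic, it is then spanned by the vectors $(\gamma-1)e$ with $e\in V$
and $\gamma\in\pi_1(M_i)$, and hence it is rational. Algebraicity is not
affected by isogenies. So we may assume that $B$ is irreducible.

Suppose that $B$ is compact. The potentials of $\omega$ are continuous, so
its class is K\"ahler by Richberg's theorem. A holomorphic 2-form $\alpha$
is bounded, hence parallel by Bochner's formula. If $\alpha\neq0$, it is
nondegenerate on $M$, so $M$ is Ricci flat and therefore flat. Also
$\omega^n$ is a constant multiple of $(\alpha\wedge\bar\alpha)^{n/2}$, which
by (a) is a smooth volume form on $B$. By uniqueness~\cite{Bl}, $\omega$ is
Yau's smooth metric. But a compact flat manifold is not simply connected.
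So $H^{2,0}(B)=0$ and $B$ is projective. The period map is algebraic by
Borel's theorem~\cite{Bo}, and $\sigma$ is algebraic because it extends as
in the proof of Theorem~\ref{dist}.

From now on $B$ is noncompact, and $\cK$ is the field of
Proposition~\ref{field}. We first construct an algebraic model of the
structure. Let $M'\to M$ be a connected finite Galois cover trivializing
$V/3V$, and let $M'\to\mathcal A$ be the period map to the Siegel variety
of level three. For a suitable large $k$, finitely many cusp forms
$t\in H^0(\mathcal A,(\det E)^k)$ embed $\mathcal A$ in projective space,
and finitely many cusp forms $\xi$ generate $E\otimes(\det E)^k$. This
follows from the ampleness of $\det E$ on the Baily-Borel
compactification. Cusp forms have bounded Hodge norm, so through $\sigma$
they become bounded contravariant tensors on $M'$.

Let $y\in\cK^n$ be coordinates at $p$ and put
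$J=dy_1\wedge\dots\wedge dy_n$. Consider the meromorphic functions $tJ^k$
and $\xi(dy_i)J^k$ on $M'$. By Proposition~\ref{field}(ii), the elementary
symmetric functions of their conjugates lie in $\cK$. So they generate a
finite extension $\cK'$ of $\cK$. Choose a finite \'etale map $Z'\to Z$ of
smooth affine varieties with function fields $\cK'$ and $\cK$. After
shrinking $Z$, the ratios of the $t$ define a morphism $Z'\to\mathcal A$,
and the functions $\xi(dy_i)/t$ define an algebraic isomorphism
$E\to TZ'$. The natural meromorphic map from $M'$ to $Z'$ is biholomorphic
on some open set, where it identifies these data with those of $M'$. By
analytic continuation they form an algebraic special K\"ahler structure on
$Z'$. Let $\omega'$ be its K\"ahler form.

Next we use completeness to embed $Z$ in $B$. Call a holomorphic germ
$\iota':(Z',z)\to B$ \textsl{good} if it has generic rank $n$ and
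$h\circ\iota'=h$ for all $h\in\cK$. Since $\cK$ separates points, there is
at most one good germ at each $z$. Good germs exist on the open set just
mentioned. Let $U$ be the component of their domain which contains it. By
analyticity $\iota'^*\omega=\omega'$ on $U$, so $\iota'$ does not increase
lengths.

If $U\neq Z'$, there is a segment in $U$ ending at a point $z\notin U$. Its
image converges to some $x\in B$. Choose coordinates $y\in\cK^n$ near $x$,
with local inverse $y^{-1}$. Regarding $y$ as a rational map on $Z'$, we
have $\iota'=y^{-1}\circ y$ near the end of the segment. This formula
continues $\iota'$ along every short path near $z$ which avoids the poles
of $y$, because the continuation does not increase lengths and so cannot
leave the chart. Hence $y$ is bounded, and therefore holomorphic, near $z$.
Then $y^{-1}\circ y$ is a good germ at $z$, a contradiction.

So $\iota'$ is defined on $Z'$, and by uniqueness it descends to
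$\iota:Z\to B$. A potential of $\omega$ pulls back to a strictly psh
function, so $\iota$ has discrete fibres. It is generically injective,
hence an open embedding. Its image misses $D$ by (b), since $\nabla^\flat$
extends over it. Its image contains every point at which the coordinate
functions of $Z$ are holomorphic, again because $\cK$ separates points.

Take a compactification $\bar{Z'}$ as in Proposition~\ref{arcs}, and let
$W$ be the complement of the polar divisor of $\sigma$. By~\eqref{hodge},
$\iota'$ is uniformly continuous near each point of $W$. By completeness it
extends to a holomorphic map
\[
q:W\to B .
\]
This map is onto. Indeed, a general disc through $x\in B$ defines, after a
ramified cover, an arc in $Z'$. The arc has finite area by (a), so its
centre lies in $W$, and $q$ sends the centre to $x$.

Finally we construct algebraic charts. Let $S\subset B$ be finite, let
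$y\in\cK^n$ give coordinates at each point of $S$, and let $Y$ be the
normalization of $\C^n$ in $\cK$. Functions integral over $\C[y]$ are
holomorphic near $S$. Since $Y$ is normal, they identify a neighbourhood of
each point of $S$ with an open subset of $Y$. Choose $\bar{Z'}$ to dominate
a compactification of $Y$. Over these open subsets $\iota'$ extends
holomorphically, so $\omega'$ has locally finite mass and $\sigma$ has no
pole.

Remove from $Y$ its singular locus and the image of the polar divisor. What
is left is a Zariski open set $Y_1$ containing $S$, over which $W$ is
proper. As $B$ carries a strictly psh function, $q$ contracts the connected
components of the fibres over $Y_1$. It is constant on the general fibre,
so it descends to a holomorphic map $Y_1\to B$. The critical locus of this
map is a hypersurface disjoint from a Zariski open set, hence algebraic.
Removing it, we obtain an open embedding $Y_S\to B$ of a quasi-affine
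variety with function field $\cK$, whose image contains $S$.

Two such charts overlap exactly where the birational map between them is a
local isomorphism. So they make $B$ a smooth separated scheme, locally of
finite type. For a fixed $W$, the set $q^{-1}(Y_S)$ is the domain of the
rational map from $W$ to $Y_S$, and is Zariski open. Since $W$ is Noetherian
and $q$ is onto, finitely many charts cover $B$. Every finite subset of $B$
lies in an affine open set, so $B$ is quasi-projective by the
Chevalley-Kleiman criterion~\cite{Be}. The hypersurface $D$ misses the
Zariski open set $\iota(Z)$, so it is algebraic. The period map and
$\sigma$ are holomorphic on $M$ and algebraic on $Z'$, hence algebraic on
$M$. \qed

Applying the theorem to the universal cover, we see that the discriminant
of any complete structure has finitely many components.

Let $(X,\Omega)$ be a connected holomorphic symplectic manifold of
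dimension $2n$. By a \textsl{projective Lagrangian fibration} we mean a
proper holomorphic surjection $\pi$ from $X$ to a complex manifold $B$
which admits a relatively ample line bundle $\cL$, and whose fibres are
connected and have only Lagrangian components. Then $B$ is simply connected
if $X$ is.

\begin{theorem}\label{hk}
Let $\pi:X\to B$ be a projective Lagrangian fibration with $B$ simply
connected. Suppose that $X$ has a complete K\"ahler metric for which the
Poisson tensor $\Omega^{-1}$ is bounded, for example a complete
hyperk\"ahler metric. Then $X$ and $B$ are quasi-projective varieties and
$\pi$ is a morphism. In particular $X$ has finite topological type.
\end{theorem}

{\bf Proof:} The regular values of $\pi$ carry a special K\"ahler
structure~\cite{Fr} with $V=R^1\pi_*\mathbb Z$ and
$\sigma(v)=i_v\Omega$, polarized by $\cL$. The K\"ahler form $\Theta$ of
$X$ gives a second flat polarization, so the two Hodge metrics are
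uniformly equivalent. If $v^h$ denotes the horizontal lift of $v\in T_bB$,
it follows that
\begin{equation}\label{lift}
c\int_{X_b}|v^h|^2\,\Theta^n\leq|v|_\omega^2
\leq C\int_{X_b}|v^h|^2\,\Theta^n,
\end{equation}
where $c$ is uniform on $B$ and $C$ is uniform on compact sets. The left
inequality shows that $\omega$ dominates a smooth Hermitian form. The right
one says that $\omega\leq C\pi_*\Theta^{n+1}$. By Varouchas~\cite{Va},
$\Theta^{n+1}$ is $dd^c$ of a smooth form near any compact analytic subset
of dimension $n$. So $\pi_*\Theta^{n+1}$ has locally bounded potentials, and
hence so does the extension of $\omega$ by zero. This proves (a), and we
define $D$ and $M$ so that (b) holds.

The family of abelian varieties $A=T^*M/V^*$ acts on $X_M=\pi^{-1}(M)$ by
Hamiltonian flows. By continuity every orbit map $o_x:A_b\to X_b$ pulls
$c_1(\cL)$ back to a polarization. So the stabilizers are finite, and $\pi$
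is a submersion over $M$. Horizontal transport preserves the measure
$\Theta^n$ on the fibres. By~\eqref{lift}, almost every horizontal lift of a
path of finite length in $M$ has finite length, and so converges in $X$.
Thus the structure is complete. By Theorem~\ref{main}, $B$, $D$ and $A$ are
algebraic.

Let $\mathcal N$ be the symmetric line bundle on $A$ obtained by pulling
back the Poincar\'e bundle along the graph of the polarization. The map
$x\mapsto o_x^*\cL^2\otimes\mathcal N^{-1}$ is a finite \'etale cover from
$X_M$ to the dual family $A^\vee$. By the Riemann existence theorem $X_M$
is algebraic. Pulling back a suitable symmetric line bundle from $A^\vee$,
we obtain an algebraic line bundle $\cH$ on $X_M$ which is fibrewise
isomorphic to a power $\cL^r$. Extend $X_M$ to a smooth variety $X'$ with a
projective morphism $\pi':X'\to B$, and extend $\cH$ to $X'$.

The identification of $X$ and $X'$ over $M$ is bimeromorphic over $B$.
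Indeed, for $b\in M$ there are only finitely many isomorphisms
$X_b\to X'_b$ taking $\cH$ to $\cL^r$. Over a small ball in $B$, their
graphs form a constructible subset of the relative Hilbert space of
$X\times_BX'$ with a fixed Hilbert polynomial, and this space is proper over
the ball. Our identification is one component of that subset, so the
closure of its graph is analytic.

The form $\Omega^n$ is therefore holomorphic on $X'$, and it vanishes along
every divisor which is exceptional over $X'$. It has no zeros on $X$, so
every divisor of $X$ appears on $X'$. Hence the transform $\cL'$ of $\cL^r$
on $X'$ satisfies $\pi'_*\cL'^k=\pi_*\cL^{rk}$ for all $k\geq0$. The bundle
$\cL'\otimes\cH^{-1}$ is trivial on the fibres over $M$. So it differs from
the pull-back of a line bundle on $B$ by a divisor supported on
$\pi'^{-1}(D)$. Such a divisor is algebraic, and we absorb it into $\cH$.
Then the projective spaces $\mathbb P(\pi_*\cL^{rk})$ and
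$\mathbb P(\pi'_*\cH^k)$ over $B$ coincide, and the second is algebraic.

Takayama~\cite{Ta} proved that a weakly pseudoconvex manifold of dimension
$N$ with a positive line bundle $\cL$ and canonical bundle $K_X$ is embedded
by sections of $(K_X\otimes\cL^l)^{N+2}$ when $l>N(N+1)/2$. Apply this to
the preimages of small balls. As $K_X$ is trivial, a single $k$ makes
$\cL^{rk}$ relatively very ample over all of $B$. Then $X$ is the closure of
the image of $X_M$ in $\mathbb P(\pi'_*\cH^k)$, which is a quasi-projective
variety. \qed

Each of the three global hypotheses in Theorem~\ref{hk} is needed. A
Weierstrass fibration over $\C$ with general entire coefficients has
infinitely many singular fibres, so completeness is needed. Nonalgebraic
elliptic K3 surfaces show that $\pi$ must be projective. The product of a
nonalgebraic torus and an abelian variety shows that the hypothesis on
$\pi_1(B)$ cannot simply be omitted. In view of~\cite{Hw,OA} one expects
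the noncompact factors $B_i$ to be affine spaces; we have not proved this.

\end{document}
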